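\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\twr}{\mathbf{twr}}
\newcommand{\ar}{\mathrm{ar}}
\newcommand{\ferr}{f_{\mathrm{err}}}
\newcommand{\fpsr}{f_{\mathrm{psr}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Theorem C}

\title{Efficient arithmetic regularity partitions of every order}
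\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Higher-order arithmetic regularity lemmas partition $\F_p^n$ into the level sets of jointly equidistributed polynomials. The equidistribution comes from the regularity lemma for polynomials of Green and Tao \cite{GT} and of Kaufman and Lovett \cite{KL}, whose proof gives Ackermann-type bounds. This paper shows that the bounds become polynomial when the error is measured in total variation: any $m$ polynomials of degree at most $d<p$ are polynomials in $(mts)^{O_d(1)}$ forms whose restrictions to a random $t$-dimensional subspace are within $p^{-s}$ of being uniformly random. We deduce an arithmetic regularity lemma of every order $d<p$, together with a counting lemma, whose complexity is a tower of height $O(\delta^{-2})$. We also show that the layer of highest degree alone must have size a tower of height $\Omega(\delta^{-2})$, which in the quadratic case answers a question of Gladkova \cite{Gla}. Further consequences are a worst-case to average-case reduction for polynomials with polynomial loss, and a single-exponential bound on the list size of Reed--Muller codes up to their minimum distance.
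\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's regularity lemma \cite{Sze} divides the vertices of a graph into boundedly many classes, most pairs of which look random. It is used together with a \emph{counting lemma}, which recovers the number of copies of a fixed subgraph from the densities between the classes. Gowers \cite{Gow} proved that the number of classes has to be of tower type, where $\twr(0)=1$, $\twr(i+1)=2^{\twr(i)}$, and $\twr(x)$ means $\twr(\lfloor x\rfloor)$. For hypergraphs the cost rises with the uniformity. Moshkovitz and Shapira \cite{MS} showed that $k$-uniform hypergraphs require the $k$-th level of the Ackermann hierarchy, in which the tower function is the second.

The arithmetic counterpart of Szemer\'edi's lemma is due to Green \cite{Gre}. It partitions $\F_p^n$ into cosets of a subspace, and here too tower-type bounds are necessary \cite{Gre,HLMS}. Cosets suffice for counting three-term progressions, but longer progressions call for level sets of polynomials of higher degree \cite{Mon,HHL}. Throughout the paper, $d\geq2$ is an integer, $p>d$ is a prime, $V=\F_p^n$ and $e_p(x)=\exp(2\pi ix/p)$. A \emph{form} is a homogeneous polynomial.

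\begin{definition}[Factor]
A \emph{factor} of degree at most $d$ and \emph{complexity} $D$ is a list $\cB=(X_1,\ldots,X_D)$ of polynomials on $V$ with degrees in $\{1,\ldots,d\}$. We identify it with a map $V\to\F_p^D$, and with the partition of $V$ into the non-empty fibres of this map, called \emph{atoms}. The \emph{$k$-th layer} of $\cB$ consists of the $X_i$ of degree exactly $k$. The factor is \emph{homogeneous} if every $X_i$ is a form.
\end{definition}

Below, $\E(f|\cB)$ is the function obtained by averaging $f$ over each atom, and $\|\cdot\|_{U^{d+1}}$ is the Gowers norm.

\begin{definition}[Regularity partition]\label{def:reg}
Let $\delta>0$ and $\omega:\mathbb{N}\to[1,\infty)$. A factor $\cB$ of degree at most $d$ and complexity $D$ is a \emph{$(\delta,\omega)$-regularity partition of order $d$} for $f:V\to[0,1]$ if
\[
f=\E(f|\cB)+\ferr+\fpsr,\qquad \|\ferr\|_{L_2}\leq\delta,\qquad \|\fpsr\|_{U^{d+1}}\leq 1/\omega(D).
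\]
\end{definition}

Such a partition yields a counting lemma only if one knows how linear configurations are distributed among its atoms. The usual remedy is to ask that $\cB$ have \emph{high rank} in terms of its own complexity, which the regularity lemma for polynomials \cite{GT,KL} achieves by refinement. This step is very expensive. Each polynomial of low rank is replaced by several of smaller degree, which increases the complexity and hence the rank required of all the others. The resulting bound climbs one level of the Ackermann hierarchy with each degree, just as for hypergraphs.

For $d=2$, Gladkova \cite{Gla} verified that this argument still gives a tower, and proved that the linear layer must be of tower-type size. Two questions remain. The first, posed in \cite{Gla}, is whether the quadratic layer must also be this large; the best lower bound recorded there is an exponential one of Terry and Wolf \cite{TW}. The second is whether tower-type bounds are possible beyond the quadratic case, or whether any regularity lemma that supports counting must grow as it does for hypergraphs.

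This paper answers both questions. Its starting point is to state directly the property that counting needs.

\begin{definition}[Equidistribution]\label{def:equi}
Let $\cB=(X_1,\ldots,X_D)$ be a homogeneous factor, and let $\cM_t$ be the vector space of all tuples $(Y_1,\ldots,Y_D)$ in which $Y_i$ is a form of degree $\deg X_i$ on $\F_p^t$ (possibly zero). We say that $\cB$ is \emph{$(t,\eps)$-equidistributed} if, for a uniformly random linear map $A:\F_p^t\to V$, the law of $\cB\circ A$ is within $\eps$ of the uniform law on $\cM_t$ in total variation.
\end{definition}

The property is preserved when $t$ is decreased, and for $t=1$ it says that $\cB(x)$ is within $\eps$ of being uniform on $\F_p^D$. High rank gives more, namely that \emph{every} element of $\cM_t$ occurs with about the right probability. Definition \ref{def:equi} permits a small proportion of exceptions, much as Szemer\'edi's lemma permits irregular pairs. Our main result is that this concession reduces the bounds from Ackermann-type to polynomial. In its statement, the \emph{weighted degree} of a polynomial in $X_1,\ldots,X_D$ is computed by giving the $i$-th variable weight $\deg X_i$.

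\begin{mainA}[Regularity for polynomials with polynomial bounds]
There is a constant $C=C(d)$ with the following property. Let $m,t,s\geq2$ be integers and let $P_1,\ldots,P_m$ be polynomials of degree at most $d$ on $V$. Then there is a homogeneous factor $\cB$, of degree at most $\max_i\deg P_i$ and complexity at most $(mts)^C$, such that
\begin{enumerate}[label=(\roman*)]
\item $\cB$ is $(t,p^{-s})$-equidistributed;
\item each $P_i$ equals $F_i(\cB)$ for a polynomial $F_i$ of weighted degree at most $\deg P_i$;
\item for any further polynomials $Q_1,\ldots,Q_m$ of degree at most $d$, one can append forms of degree at most $d$ to $\cB$ so that the resulting factor has complexity at most $(mts)^C$, satisfies (i), and satisfies (ii) for $Q_1,\ldots,Q_m$.
\end{enumerate}
\end{mainA}

Two earlier regularisation theorems have polynomial bounds. Lampert and Ziegler \cite{LZ} place the $P_i$ in the \emph{ideal} generated by a collection that has high rank in a relative sense, so the $P_i$ need not be functions of that collection. Moshkovitz and Woodruff \cite{MW} do write the $P_i$ as polynomials in few forms, and guarantee (with a pointwise error term) that \emph{one} of these forms is almost independent of the rest. In Theorem A all the forms are almost independent, and they remain so on linear configurations. The proof is elementary. In particular, it does not use the theorem of Janzer \cite{Jan} and Mili\'cevi\'c \cite{Mil19} that biased polynomials have polylogarithmic rank, and in fact reproves it.

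Theorem A leads to a tower-type regularity lemma of every order. We write $\exp^{(h)}$ for the $h$-fold iterated exponential.

\begin{mainB}[Tower-type upper bound in every order]
For all $t,h\geq1$ there are constants $C=C(p,d,t,h)$ and $c=c(d)>0$ with the following property. Let $0<\delta\leq1/2$ and suppose that $\omega(D)\leq\exp^{(h)}(D+1/\delta)$ for all $D$. Then every $f:V\to[0,1]$ has a homogeneous $(\delta,\omega)$-regularity partition of order $d$ and complexity $D\leq\twr(C\delta^{-2})$ which is $(t,\min(\delta,p^{-D^c}))$-equidistributed.
\end{mainB}

The accompanying counting lemma is Proposition \ref{prop:count}. Our last main result shows that the height in Theorem B is optimal, and that it is already needed for the top layer.

\begin{mainC}[Tower-type lower bound on the top layer]
Let $0<\delta\leq1/(16p^2)$ and suppose that $\omega(D)\geq p^{D+10}$ for all $D$. For every $K$ and all sufficiently large $n$, there is a function $f:V\to\{0,1\}$ such that every $(\delta,\omega)$-regularity partition of order $d$ for $f$ of complexity at most $K$ contains at least $\twr\big((16p^2\delta)^{-2}\big)$ polynomials of degree exactly $d$.
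\end{mainC}

Some restriction on the total complexity is unavoidable, since the $n$ coordinate functions form a regularity partition with no quadratic layer, but $K$ is arbitrary. Theorem C assumes nothing about rank or equidistribution, and its hypothesis on $\omega$ follows for small $\delta$ from the hypothesis $\omega(D)\geq\delta^{-2/3}p^D$ of \cite{Gla}. The case $d=2$ therefore settles the question about the quadratic layer.

Theorem A can replace the high-rank lemma in other arguments as well. Section \ref{sec:A} gives two examples, the worst-case to average-case reduction of Kaufman and Lovett \cite{KL} and the list-decoding theorem of Bhowmick and Lovett \cite{BL}. It is not a universal replacement, because it says nothing about a prescribed atom. For instance, $(x_1,\ldots,x_m,\sum_jx_jy_j)$ is $(1,p^{-m})$-equidistributed, yet some of its fibres are empty. We make no claim about removal lemmas, or about the case $p\leq d$.

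Section \ref{sec:proc} describes the regularisation procedure, Section \ref{sec:A} deduces Theorem A and its corollaries, and Section \ref{sec:size} contains the proofs of Theorems B and C.

\section{A regularisation procedure}\label{sec:proc}

The procedure tests each layer for uniformity \emph{conditionally on the layers below it}. Working relative to the lower layers is in the spirit of \cite{LZ}. The gain here is that a union bound is needed only over the characters of the layer being tested, so the accuracy required in degree $k$ does not depend on the number of forms of smaller degree. When the test fails, we eliminate one form of degree $k$, and the number of forms that this adds in degree $j<k$ depends only on the layers above $j$. The lower layers therefore never affect the size of the higher ones.

A \emph{system} is a tuple $\cX=(\cX_1,\ldots,\cX_d)$ in which $\cX_k$ is a vector space of forms of degree $k$ on $V$. Choosing bases gives a homogeneous factor, whose atoms and equidistribution do not depend on the choice. We say that $\cX$ \emph{determines} a function \emph{up to $\gamma$} if that function agrees, outside a set of density at most $\gamma$, with one that is constant on the atoms of $\cX$. This applies equally to vector-valued functions such as other factors, and the errors add when such statements are chained.

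Fix $t$. For $h=(h_1,\ldots,h_t)\in V^t$, let $A_h$ be the linear map $y\mapsto\sum_iy_ih_i$. The coefficient of the monomial $y^\alpha$ in a polynomial $R(y)$ is denoted by $[y^\alpha]R$. As $d<p$, a polynomial of degree at most $d$ is determined by its values.

\begin{definition}[Obstruction]
Let $2\leq k\leq d$ and $0<\eta\leq1$. Let $(P_\alpha)$ be a family of elements of $\cX_k$, not all zero, indexed by the monomials $y^\alpha$ of degree $k$ in $t$ variables, and put
\[
\Phi(h)=\sum_\alpha[y^\alpha]P_\alpha(A_hy).
\]
The family is a \emph{$(k,\eta)$-obstruction} for $\cX$ if $|\E_{h}e_p(\Phi(h))g(h)|\geq\eta$ for some function $g:V^t\to\mathbb{C}$, with $|g|\leq1$, that depends only on the polynomials $Q\circ A_h$ for $Q\in\cX_1\cup\dots\cup\cX_{k-1}$.
\end{definition}

\begin{lemma}\label{lem:noobs}
If $\cX$ has no $(k,\eta_k)$-obstruction for any $2\leq k\leq d$, then it is $(t,\eps)$-equidistributed with $\eps=\sum_{k=2}^d\eta_kp^{t^k\dim\cX_k}$.
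\end{lemma}

\begin{proof}
Let $Y_k$ be the result of composing a basis of $\cX_k$ with $A_h$, where $h$ is uniformly random. It takes values in a vector space $E_k$ of size at most $p^{t^k\dim\cX_k}$. The variable $Y_1$ is exactly uniform, because it comes from linearly independent linear forms.

Let $k\geq2$. For every non-trivial character $\chi$ of $E_k$ we have $\chi(Y_k)=e_p(\Phi(h))$ for some family $(P_\alpha)$ that is not identically zero. Taking $g$ to be the conjugate phase of $\E(\chi(Y_k)\mid Y_1,\ldots,Y_{k-1})$ shows that
\[
\E\big|\E(\chi(Y_k)\mid Y_1,\ldots,Y_{k-1})\big|<\eta_k.
\]
By Fourier inversion on $E_k$, replacing $Y_k$ by an independent uniform variable changes the law of $(Y_1,\ldots,Y_k)$ by at most $\eta_k|E_k|$ in total variation. Making these replacements for $k=d,d-1,\ldots,2$ in turn proves the lemma.
\end{proof}

The next lemma extends an argument of Bogdanov and Viola \cite{BV}, who recover a biased polynomial from a random sample of its derivatives. The sample is taken from a random subspace, as in the Goldreich--Levin algorithm \cite{GL}, so that only logarithmically many directions are involved.

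\begin{lemma}[Removing an obstruction]\label{lem:step}
Let $(P_\alpha)$ be a $(k,\eta)$-obstruction for $\cX$, let $\cZ\leqslant\cX_k$ be a subspace that does not contain every $P_\alpha$, and let $r$ be an integer with $p^r\geq p^3\eta^{-3}$. Then there is a system $\cX^+$ such that
\begin{enumerate}[label=(\roman*)]
\item $\cX_j^+=\cX_j$ for $j>k$, and $\cX_k^+$ is a hyperplane of $\cX_k$ containing $\cZ$;
\item for $j<k$, the space $\cX_j^+$ is obtained by adjoining at most $(rt)^d\sum_{i>j}\dim\cX_i$ forms to $\cX_j$;
\item $\cX^+$ determines $\cX$ up to $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $k<p$, the multinomial coefficients $\binom{k}{\alpha}$ are non-zero in $\F_p$, and the monomials $c^\alpha$ of degree $k$ are linearly independent functions of $c\in\F_p^t$. We may therefore choose $c$ such that
\[
P=\sum_\alpha\binom{k}{\alpha}c^\alpha P_\alpha
\]
does not lie in $\cZ$. Let $\cX_k^+$ be a complement of $\langle P\rangle$ in $\cX_k$ that contains $\cZ$.

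For $x\in V$, write $h+cx=(h_1+c_1x,\ldots,h_t+c_tx)$, and define
\[
\psi_h(x)=e_p\big(\Phi(h+cx)-P(x)\big)\,g(h+cx).
\]
Put $\beta=\E_he_p(\Phi(h))g(h)$, so that $|\beta|\geq\eta$. The map $h\mapsto h+cx$ is a bijection of $V^t$, and hence
\begin{equation}\label{eq:BV}
\E_h\psi_h(x)=\beta\,e_p(-P(x))\qquad\text{for every }x\in V.
\end{equation}

\begin{claim}\label{cl:deriv}
Let $W\leqslant V$ and $h\in W^t$. Then $\psi_h(x)$ is a function of the values at $x$ of the forms in $\cX_1,\ldots,\cX_{k-1}$ and of the directional derivatives $\partial_{w_1}\cdots\partial_{w_l}Q$, where $l\geq1$, $w_1,\ldots,w_l\in W$ and $Q\in\cX_1\cup\dots\cup\cX_k$.
\end{claim}

\begin{proof}[Proof of Claim]
For a form $Q$ of degree $j\leq k$ and $y\in\F_p^t$, Taylor's formula gives
\[
Q(A_{h+cx}y)=Q\big((c\cdot y)x+A_hy\big)=(c\cdot y)^jQ(x)+\sum_{l=1}^j\frac{(c\cdot y)^{j-l}}{l!}\,\partial_{A_hy}^{\,l}Q(x),
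\]
and $A_hy\in W$. Applied with $j<k$, this deals with the factor $g(h+cx)$. Applied to $Q=P_\alpha$, its first term contributes $\binom{k}{\alpha}c^\alpha P_\alpha(x)$ to $\Phi(h+cx)$. These contributions add up to $P(x)$, so $\Phi(h+cx)-P(x)$ involves only derivatives.
\end{proof}

Choose $h^{(1)},\ldots,h^{(r)}\in V^t$ independently and uniformly at random, and let $W$ be the span of their $rt$ components. Let $L\subseteq\F_p^r$ contain one non-zero point from each line through the origin, so that $|L|\geq p^{r-1}$. The tuples $h(z)=\sum_iz_ih^{(i)}$ with $z\in L$ lie in $W^t$, and they are uniform and pairwise independent. By \eqref{eq:BV}, for each fixed $x$ the average
\[
\Psi(x)=\E_{z\in L}\psi_{h(z)}(x)
\]
has mean $\beta e_p(-P(x))$ and variance at most $p^{1-r}$. The $p$ numbers $\beta e_p(a)$ are at distance at least $4\eta/p$ from one another. By Chebyshev's inequality, rounding $\Psi(x)$ to the nearest of them recovers $P(x)$ except with probability at most $p^{3-r}/(4\eta^2)\leq\eta$. Fix $h^{(1)},\ldots,h^{(r)}$ for which $P(x)$ is recovered outside a set of density at most $\eta$.

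For $j<k$, adjoin to $\cX_j$ the derivatives of degree $j$ that appear in Claim \ref{cl:deriv}. By multilinearity it is enough to differentiate bases of $\cX_{j+1},\ldots,\cX_k$ along the $rt$ vectors spanning $W$, which gives (ii). The function $\Psi$ is constant on the atoms of $\cX^+$, and $\cX_k=\cX_k^+\oplus\langle P\rangle$, which gives (iii).
\end{proof}

We now iterate Lemma \ref{lem:step}. The iteration runs in two stages, the first of which leaves enough room for the second.

\begin{prop}[Approximate regularisation]\label{prop:approx}
Let $m,t,s\geq2$, put $a=d^2+3d+1$ and $U=(mts)^{(a+5)^{d-1}}$, and let $P_1,\ldots,P_m$ be polynomials of degree at most $d$. There is a system $\cX$, of degree at most $\max_i\deg P_i$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\cX$ has complexity at most $U$, is $(t,p^{-s})$-equidistributed, and determines the tuple $(P_1,\ldots,P_m)$ up to $p^{-s}$.
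\item For any $Q_1,\ldots,Q_m$ of degree at most $d$, there is a system $\cX'$ with $\cX'_k\supseteq\cX_k$ for all $k$ which satisfies (i) with the $Q_i$ in place of the $P_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $U_d=mts$ and $b_d=m$. For $j=d-1,\ldots,1$, set $b_j=U_{j+1}^{a+2}$ and $U_j=U_{j+1}^{a+5}$, so that $U_1=U$. For $k\geq 2$, let
\[
\eta_k=p^{-(s+1+U_kt^k)}\qquad\text{and}\qquad r_k=3(s+2+U_kt^k).
\]
Then $p^{r_k}=p^3\eta_k^{-3}$. Since $U_k\geq\max(8,t,s+2)$, we also have $r_kt\leq6U_k^{d+2}\leq U_k^{d+3}$. A \emph{step of degree $k$} will mean an application of Lemma \ref{lem:step} with $\eta=\eta_k$ and $r=r_k$. Part (ii) of that lemma has the following consequence.
\begin{equation}\label{eq:cost}
\parbox{0.85\textwidth}{If $k>j$ and the layers of degree greater than $j$ have total dimension at most $U_{j+1}$, then a step of degree $k$ adds at most $U_{j+1}^a$ forms of degree $j$.}
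\end{equation}

\textbf{Stage 1.} Begin with $\cX_k$ spanned by the homogeneous parts of degree $k$ of the $P_i$. Suppose that, for some $k\geq2$, there are spaces $\cY_j$ of forms of degree $j$ for $j<k$, with $\dim\cY_j\leq b_j$, such that replacing each $\cX_j$ by $\cX_j+\cY_j$ gives a system with a $(k,\eta_k)$-obstruction. In that case, make this replacement and perform a step of degree $k$ with $\cZ=0$. Repeat for as long as possible.

Let $n_j$ be the number of forms placed in the $j$-th layer up to a given moment, counting the initial ones and bases of the spaces $\cY_j$. The dimension of this layer has never exceeded $n_j$. There have been at most $n_j$ steps of degree $j$, since each of them lowers that dimension by one.

\begin{claim}\label{cl:count}
At every moment, $\sum_{i\geq j}(n_i+b_i)\leq U_j$ for all $j$.
\end{claim}

\begin{proof}[Proof of Claim]
We use downward induction on $j$. Nothing is ever added to the top layer, so $n_d+b_d\leq2m\leq U_d$. Let $j<d$ and $u=U_{j+1}$. After the start, forms enter the $j$-th layer only in connection with steps of degree greater than $j$. By induction there are at most $u$ such steps, and \eqref{eq:cost} applies to each. Hence $n_j\leq m+u(b_j+u^a)\leq u^{a+4}$, and the sum in question is at most $u+u^{a+4}+u^{a+2}\leq U_j$.
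\end{proof}

It follows that Stage 1 terminates. Let $\cX$ be the final system. Its complexity is at most $U$, and its degree has not increased. It has no $(k,\eta_k)$-obstruction for any $k$, so by Lemma \ref{lem:noobs} it is equidistributed with error at most $d\,p^{-s-1}\leq p^{-s}$. It determines the $P_i$ up to $\sum_kU_k\eta_k\leq p^{-s}$. This proves (i).

\textbf{Stage 2.} Begin with the system $\cX'$ obtained by adjoining to $\cX$ the homogeneous parts of the $Q_i$ of positive degree. While $\cX'$ has a $(k,\eta_k)$-obstruction that is not contained in $\cX_k$, perform a step of degree $k$ with $\cZ=\cX_k$. The inclusions $\cX'_k\supseteq\cX_k$ are preserved throughout.

Let $n'_j$ be the number of forms added to the $j$-th layer in this stage. There are at most $n'_j$ steps of degree $j$. We check by downward induction that $n'_j\leq b_j$ at every moment. This is clear for $j=d$. For $j<d$ and $u=U_{j+1}$, the inductive hypothesis and Claim \ref{cl:count} show that there are at most $u$ steps of degree greater than $j$, and that the layers of degree greater than $j$ have total dimension at most $u$. By \eqref{eq:cost}, $n'_j\leq m+u^{a+1}\leq b_j$.

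Stage 2 therefore terminates, with $\cX'_j=\cX_j+\cY_j$ for some spaces $\cY_j$ of dimension at most $b_j$. Any remaining $(k,\eta_k)$-obstruction for $\cX'$ would be contained in $\cX_k$, and would thus have allowed Stage 1 to continue. So there is none. Since $\sum_{i\geq k}\dim\cX'_i\leq U_k$ and there were at most $U_k$ steps of degree $k$, the estimates used for (i) apply to $\cX'$ as well.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

Proposition \ref{prop:approx} recovers the given polynomials only outside a small set. For factors of high rank, the passage from approximate to exact representation is due to Green and Tao \cite{GT} and Kaufman and Lovett \cite{KL}. The following lemma, proved in Appendix \ref{app}, shows that equidistribution with a constant error is enough.

\begin{lemma}[Approximate representations are exact]\label{lem:exact}
Let $\eps\leq2^{-3d-7}$, and let $\cB$ be a homogeneous factor that is $(d+2,\eps)$-equidistributed. If $\cB$ determines a polynomial $P$ of degree at most $d$ up to $\eps$, then $P=F(\cB)$ for a polynomial $F$ of weighted degree at most $\deg P$.
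\end{lemma}

\begin{proof}[Proof of Theorem A]
At the cost of increasing $C$, we may assume that $t\geq d+2$ and $s\geq3d+7$. Let $\cB$ be a basis of the system $\cX$ from Proposition \ref{prop:approx}. Then (i) holds, and (ii) follows from Lemma \ref{lem:exact}. For (iii), extend $\cB$ to a basis of $\cX'$ and apply Lemma \ref{lem:exact} again.
\end{proof}

To see that Theorem A contains the bias--rank theorem of \cite{Jan,Mil19} for polynomials, let $P$ have degree $d$ and $|\E_xe_p(P(x))|\geq p^{-s}$. Write $P=F(\cB)$, where $\cB$ is $(1,p^{-s-1})$-equidistributed and has complexity $(2s)^{O_d(1)}$. A variable of weight $d$ could occur in $F$ only linearly and with a constant coefficient, and this would force $|\E_xe_p(P(x))|\leq2p^{-s-1}<p^{-s}$. So $P$ is a polynomial in $(2s)^{O_d(1)}$ forms of degree less than $d$.

The next two corollaries follow the argument of Bhowmick and Lovett \cite{BL}, with Theorem A(iii) in place of high rank. What is new in them is the bounds. The first is a quantitative form of the reduction in \cite{KL}.

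\begin{corollary}[Worst-case to average-case reduction]\label{cor:wc}
Let $m\geq2$ and $0<\eps\leq1/2$, and let $G_1,\ldots,G_m$ be polynomials of degree at most $\ell\leq d$. There is a homogeneous factor $\cB$ of degree at most $\ell$ and complexity at most $(m\log_2(1/\eps))^{O_d(1)}$ with the following property. Every polynomial $P$ of degree at most $d$ that agrees with some function of $G_1,\ldots,G_m$ on at least a $(d/p+\eps)$-proportion of $V$ is a polynomial in $\cB$ of weighted degree at most $d$.
\end{corollary}

\begin{proof}
Apply Theorem A to the $G_i$ with $t=2$ and $s=\lceil\log_2(2/\eps)\rceil$, so that $p^{-s}<\eps$. Given $P$, part (iii) provides a $(1,p^{-s})$-equidistributed factor $(\cB,\cB')$ with $P=F(\cB,\cB')$, where $F$ has weighted degree at most $d$. Any function of the $G_i$ has the form $\Gamma(\cB)$. Therefore, for some $\Gamma$ and for independent uniform vectors $Z$ and $Z'$,
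\[
\mathbb{P}\big(F(Z,Z')=\Gamma(Z)\big)>d/p.
\]
Suppose that $F$ has degree $e\geq1$ in $Z'$. Some monomial of degree $e$ in $Z'$ then has as its coefficient a non-zero polynomial in $Z$ of degree at most $d-e$. By the Schwartz--Zippel lemma, this coefficient vanishes with probability at most $(d-e)/p$. When it does not vanish, $F(Z,\cdot)-\Gamma(Z)$ has degree $e$, and so is zero with probability at most $e/p$. This contradicts the inequality above, so $F$ does not involve $Z'$.
\end{proof}

The Reed--Muller code of degree $d$ has relative distance $1-d/p$. It was shown in \cite{BL} that balls of any smaller radius contain boundedly many codewords, with a bound inherited from the high-rank regularity lemma.

\begin{corollary}[List size of Reed--Muller codes]
Let $0<\eps\leq1/2$ and $g:V\to\F_p$. At most $p^{\eps^{-O_d(1)}}$ polynomials of degree at most $d$ agree with $g$ on at least a $(d/p+\eps)$-proportion of $V$.
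\end{corollary}

\begin{proof}
Regard each function $P:V\to\F_p$ as a map $\widetilde P$ from $V$ to the standard basis of $\mathbb{R}^p$, so that the proportion of agreement is $\langle\widetilde g,\widetilde P\rangle$. Start with the trivial factor $\cI$. While some $P$ of degree at most $d$ satisfies $\langle\widetilde g-\E(\widetilde g|\cI),\widetilde P\rangle\geq\eps/2$, append $P$ to $\cI$. By the Cauchy--Schwarz inequality and Pythagoras' theorem, each such step increases $\|\E(\widetilde g|\cI)\|_{L_2}^2$ by at least $\eps^2/4$, so there are at most $4/\eps^2$ steps.

At the end, every polynomial $P$ that we wish to count satisfies $\langle\E(\widetilde g|\cI),\widetilde P\rangle\geq d/p+\eps/2$. Choosing the most common value of $P$ on each atom gives a function of $\cI$ that agrees with $P$ on at least this proportion of $V$. By Corollary \ref{cor:wc}, all such $P$ are polynomials of degree at most $d$ in a single factor of complexity $D\leq\eps^{-O_d(1)}$. There are at most $p^{(D+1)^d}$ of these.
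\end{proof}

\section{Size of higher-order regularity partitions}\label{sec:size}

We begin with the upper bound, which combines Theorem A with the standard energy increment argument. The \emph{energy} of a factor $\cB$ is $\|\E(f|\cB)\|_{L_2}^2\in[0,1]$. If $\cI$ refines $\cB$, then its energy exceeds that of $\cB$ by $\|\E(f|\cI)-\E(f|\cB)\|_{L_2}^2$. We need the following theorem of Gowers and Mili\'cevi\'c \cite{GM}. Mili\'cevi\'c \cite{Mil26} has since obtained quasipolynomial bounds, which would affect only the constant in Theorem B.

\begin{theorem}[Inverse theorem for the $U^{d+1}$-norm \cite{GM}]\label{thm:inverse}
There is an integer $h_0=h_0(p,d)$ such that, if $g:V\to[-1,1]$ satisfies $\|g\|_{U^{d+1}}\geq\eta>0$, then $|\E_xg(x)e_p(P(x))|\geq1/\exp^{(h_0)}(1/\eta)$ for some polynomial $P$ of degree at most $d$.
\end{theorem}

\begin{proof}[Proof of Theorem B]
We construct homogeneous factors $\cB_i$ of complexity $D_i$, each of which is $(t,\min(\delta,p^{-D_i^c}))$-equidistributed. Let $\cB_0$ be the trivial factor.

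Given $\cB_i$, put $\theta=1/\exp^{(h_0)}(\omega(D_i))$ and start with $\cI=\cB_i$. While $\|f-\E(f|\cI)\|_{U^{d+1}}>1/\omega(D_i)$, append to $\cI$ the polynomial provided by Theorem \ref{thm:inverse}. This increases the energy by at least $\theta^2$, so we stop with a factor $\cI$ of complexity at most $D_i+\theta^{-2}$. If $\|\E(f|\cI)-\E(f|\cB_i)\|_{L_2}\leq\delta$, then $\cB_i$ is the required partition, with $\ferr=\E(f|\cI)-\E(f|\cB_i)$ and $\fpsr=f-\E(f|\cI)$.

Otherwise, apply Theorem A to $\cI$ with all three parameters equal to
\[
N=\lceil D_i+\theta^{-2}+t+1/\delta\rceil,
\]
and call the result $\cB_{i+1}$. It refines $\cI$, it has complexity $D_{i+1}\leq N^{3C(d)}$, and it is $(t,p^{-N})$-equidistributed. With $c=1/(3C(d))$ we have $p^{-N}\leq\min(\delta,p^{-D_{i+1}^c})$, as required.

The energy of $\cB_{i+1}$ exceeds that of $\cB_i$ by more than $\delta^2$, so there are at most $\delta^{-2}$ rounds. Moreover, $D_{i+1}+1/\delta\leq\exp^{(h_1)}(D_i+1/\delta)$ for some $h_1=h_1(p,d,t,h)$. The final complexity is therefore at most $\twr(C\delta^{-2})$.
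\end{proof}

Next we give the counting lemma. Non-zero vectors $y_1,\ldots,y_k\in\F_p^t$ describe the linear configurations $(Ay_1,\ldots,Ay_k)$, where $A:\F_p^t\to V$ is linear. They have \emph{Cauchy--Schwarz complexity at most $d$} if, for each $i$, the other vectors can be divided into $d+1$ classes, none of which has $y_i$ in its span. In that case the generalised von Neumann theorem (see \cite{GW,HHL}) states that
\begin{equation}\label{eq:vN}
\Big|\E_A\prod_{j}g_j(Ay_j)\Big|\leq\|g_i\|_{U^{d+1}}\qquad\text{whenever }|g_j|\leq1\text{ for all }j\neq i.
\end{equation}
Let $\nu$ be the law of $(Y(y_1),\ldots,Y(y_k))$ for a uniformly random $Y\in\cM_t$. It is the uniform measure on a subspace of $(\F_p^D)^k$ that depends only on the $y_i$ and on the degrees in $\cB$. For $b\in\F_p^D$, let $\alpha(b)$ be the average of $f$ on $\cB^{-1}(b)$, or $0$ if this set is empty.

\begin{prop}[Counting lemma]\label{prop:count}
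Let $\cB$ be a $(t,\eps)$-equidistributed $(\delta,\omega)$-regularity partition of order $d$ and complexity $D$ for $f$, and let $y_1,\ldots,y_k$ have Cauchy--Schwarz complexity at most $d$. Then
\[
\sum_{b\in(\F_p^D)^k}\Big|\E_A\prod_{i=1}^kf(Ay_i)1_{\cB(Ay_i)=b_i}-\nu(b)\prod_{i=1}^k\alpha(b_i)\Big|\leq k\delta+\frac{kp^{kD}}{\omega(D)}+2\eps.
\]
\end{prop}

\begin{proof}
Write $f'=\E(f|\cB)$. With $f'$ in place of $f$, the sum is at most $2\eps$ by equidistribution. It therefore suffices to bound
\[
\E_A\Psi\big(\cB(Ay_1),\ldots,\cB(Ay_k)\big)\Big(\prod_if(Ay_i)-\prod_if'(Ay_i)\Big)
\]
for an arbitrary $\Psi:(\F_p^D)^k\to[-1,1]$. Telescope the difference into $k$ products, the $i$-th of which contains $(\ferr+\fpsr)(Ay_i)$ and otherwise has factors bounded by $1$. Since $Ay_i$ is uniform, $\ferr$ contributes at most $\delta$. For $\fpsr$, expand $\Psi$ into $p^{kD}$ characters. Each of them multiplies the $k$ functions by polynomial phases of degree at most $d$, which preserve the $U^{d+1}$-norm, and so contributes at most $1/\omega(D)$ by \eqref{eq:vN}.
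\end{proof}

Thus, when $\eps\leq\delta$ and $\omega(D)\geq p^{kD}/\delta$, all but an $O_k(\sqrt\delta)$-proportion of the tuples $b$ in the support of $\nu$ carry a weighted count equal to $(\prod_i\alpha(b_i)\pm\sqrt\delta)\nu(b)$.

We turn to the lower bound. The construction adapts those of \cite{Gre,HLMS,Gla}, in which a short `address' selects one of exponentially many linear forms. Here the address selects a form of degree $d$ and very high rank, and the successive levels occupy disjoint parts of $V$. We use the following lemma, which is \cite[Lemma 2.1]{Gla} and goes back to \cite{Gre,HLMS}.

\begin{lemma}\label{lem:span}
For every $m\geq1$ there is a list of $p^3m$ vectors in $\F_p^m$ such that every sublist containing at least three quarters of them spans $\F_p^m$.
\end{lemma}

The \emph{analytic rank} of a polynomial $P$ of degree at most $d$ is $\ar(P)=-2^d\log_p\|e_p(P)\|_{U^d}$. It depends only on the part of $P$ of degree $d$, and is positive if that part is non-zero. It is unchanged by non-zero scalar multiples and is additive over disjoint sets of variables. Monotonicity of the Gowers norms gives $|\E_xe_p(P(x))|\leq p^{-\ar(P)/2^d}$. Finally, Lovett \cite{Lov} proved that $\ar(P+Q)\leq\ar(P)+\ar(Q)$.

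\begin{proof}[Proof of Theorem C]
Let $\ell$ be the largest integer with $256p^{\ell+3}\leq\delta^{-2}$, and put $s=p^\ell$. Then $\ell\geq1$ and $s>(16p^2\delta)^{-2}$. For $1\leq j\leq s$, let $a_j=\twr(j)+3$ and $m_j=p^{\twr(j)}$. Since $p^{a_j}=p^3m_j$, Lemma \ref{lem:span} gives vectors $\xi^{(j)}_u\in\F_p^{m_j}$ indexed by $u\in\F_p^{a_j}$. Choose $\rho$ so large that
\begin{equation}\label{eq:rho}
p^{K+a_s+s+1-\rho/2^d}\leq1/(8p).
\end{equation}

Among the coordinates of $V$, single out $z_0,\ldots,z_\ell$ and $v_1,\ldots,v_{a_s}$. In the remaining coordinates, choose forms $Q_1,\ldots,Q_{m_s}$ of degree $d$ such that every non-trivial linear combination of them has analytic rank greater than $m_s\rho$. For large $n$ this is possible: take each $Q_i$ to be a sum of many products of $d$ variables, with no variable used twice. For $\xi\in\F_p^{m_j}$, write $\xi\cdot Q=\sum_{i\leq m_j}\xi_iQ_i$.

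For $1\leq j<\ell$, let $W_j=\{z_0=\dots=z_{j-1}=0,\ z_j=1\}$. For $\ell\leq j\leq s$, let the $W_j$ be distinct sets obtained by putting $z_0=1$ and fixing the values of $z_1,\ldots,z_\ell$. These are disjoint affine subspaces, and $W_j$ has codimension $\min(j,\ell)+1$. For $u\in\F_p^{a_j}$, let $W_{j,u}$ be the part of $W_j$ on which $(v_1,\ldots,v_{a_j})=u$. Define $f$ to be the indicator function of
\[
\bigcup_{j=1}^s\bigcup_{u\in\F_p^{a_j}}\big\{x\in W_{j,u}:\xi_u^{(j)}\cdot Q(x)=0\big\}.
\]

Let $\cB$ be a $(\delta,\omega)$-regularity partition of order $d$ for $f$, of complexity $D\leq K$, and let $R_1,\ldots,R_q$ be its polynomials of degree $d$.

\begin{claim}\label{cl:level}
If $1\leq j\leq s$ and $D\geq\twr(j)+j-3$, then $q\geq m_j$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose that $q<m_j$. Call $\xi\in\F_p^{m_j}$ \emph{captured} if $\ar(\xi\cdot Q-\lambda\cdot R)\leq\rho$ for some $\lambda\in\F_p^q$. The captured vectors do not span $\F_p^{m_j}$. Indeed, given a basis of captured vectors, the corresponding $\lambda$ would be linearly dependent, and subadditivity would give a non-trivial combination of the $Q_i$ of analytic rank at most $m_j\rho$.

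By Lemma \ref{lem:span}, $\xi_u^{(j)}$ is not captured for more than a quarter of all $u$. The mean of $|\ferr|^2$ on $W_j$ is at most $\delta^2p^{\ell+1}$, so one of these $u$ satisfies
\[
\E_{x\in W_{j,u}}|\ferr(x)|^2\leq4\delta^2p^{\ell+1}\leq1/(8p)^2.
\]
Put $W=W_{j,u}$ and $G=\xi_u^{(j)}\cdot Q$, and for any function $g$ let $\Lambda(g)=\E_{x\in W}g(x)e_p(-G(x))$. The form $G$ does not involve the coordinates that define $W$, and $\ar(G)>\rho$. Hence
\[
\Lambda(f)=\mathbb{P}(G=0)\geq1/p-p^{-\rho/2^d}\geq1/(2p).
\]

We now bound $\Lambda$ on each of the three terms in Definition \ref{def:reg}. The Cauchy--Schwarz inequality gives $|\Lambda(\ferr)|\leq1/(8p)$. Next, $W$ has codimension at most $a_j+j+1$, and $1_W$ is an average of phases $e_p(L)$ with $L$ affine. Since the $U^{d+1}$-norm bounds the correlation with any phase of degree at most $d$,
\[
|\Lambda(\fpsr)|\leq p^{a_j+j+1}/\omega(D)\leq p^{\twr(j)+j-6-D}\leq p^{-3}\leq1/(8p).
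\]
Finally, $\E(f|\cB)$ is a combination of at most $p^K$ phases $e_p(\mu\cdot\cB)$, with coefficients of modulus at most $1$. As $\xi_u^{(j)}$ is not captured and $d\geq2$, every polynomial $\mu\cdot\cB+L-G$ with $L$ affine has analytic rank greater than $\rho$. By \eqref{eq:rho}, it follows that $|\Lambda(\E(f|\cB))|\leq1/(8p)$. Altogether $\Lambda(f)\leq3/(8p)$, which is a contradiction.
\end{proof}

For $j=1$, the hypothesis of Claim \ref{cl:level} reads $D\geq0$. If $j\geq2$ and $q\geq m_{j-1}$, then with $T=\twr(j-1)\geq j$ we have
\[
D\geq q\geq3^T\geq2^T+T\geq\twr(j)+j,
\]
so the hypothesis holds for $j$. By induction, $q\geq m_s\geq\twr(s)$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKKLR} N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn, and D. Ron, \emph{Testing Reed--Muller codes}, IEEE Trans. Inform. Theory 51 (2005).

\bibitem{CS} O. Antol\'in Camarena and B. Szegedy, \emph{Nilspaces, nilmanifolds and their morphisms}, arXiv:1009.3825.

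\bibitem{BL} A. Bhowmick and S. Lovett, \emph{The list decoding radius for Reed--Muller codes over small fields}, IEEE Trans. Inform. Theory 64 (2018).

\bibitem{BV} A. Bogdanov and E. Viola, \emph{Pseudorandom bits for polynomials}, SIAM J. Comput. 39 (2010).

\bibitem{Gla} V. Gladkova, \emph{A note on lower bounds for arithmetic regularity partitions}, arXiv:2510.15532.

\bibitem{GL} O. Goldreich and L. A. Levin, \emph{A hard-core predicate for all one-way functions}, Proc. STOC 1989.

\bibitem{Gow} W. T. Gowers, \emph{Lower bounds of tower type for Szemer\'edi's uniformity lemma}, Geom. Funct. Anal. 7 (1997).

\bibitem{GM} W. T. Gowers and L. Mili\'cevi\'c, \emph{An inverse theorem for Freiman multi-homomorphisms}, arXiv:2002.11667.

\bibitem{GW} W. T. Gowers and J. Wolf, \emph{The true complexity of a system of linear equations}, Proc. Lond. Math. Soc. 100 (2010).

\bibitem{Gre} B. Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. 15 (2005).

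\bibitem{Mon} B. Green, \emph{Montr\'eal notes on quadratic Fourier analysis}, in Additive Combinatorics, CRM Proc. Lecture Notes 43 (2007).

\bibitem{GT} B. Green and T. Tao, \emph{The distribution of polynomials over finite fields, with applications to the Gowers norms}, Contrib. Discrete Math. 4 (2009).

\bibitem{HHL} H. Hatami, P. Hatami, and S. Lovett, \emph{Higher-order Fourier analysis and applications}, Found. Trends Theor. Comput. Sci. 13 (2019).

\bibitem{HLMS} K. Hosseini, S. Lovett, G. Moshkovitz, and A. Shapira, \emph{An improved lower bound for arithmetic regularity}, Math. Proc. Cambridge Philos. Soc. 161 (2016).

\bibitem{Jan} O. Janzer, \emph{Polynomial bound for the partition rank vs the analytic rank of tensors}, Discrete Anal. (2020).

\bibitem{KL} T. Kaufman and S. Lovett, \emph{Worst case to average case reductions for polynomials}, Proc. FOCS 2008.

\bibitem{LZ} A. Lampert and T. Ziegler, \emph{Relative rank and regularization}, Forum Math. Sigma 12 (2024).

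\bibitem{Lov} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019).

\bibitem{Mil19} L. Mili\'cevi\'c, \emph{Polynomial bound for partition rank in terms of analytic rank}, Geom. Funct. Anal. 29 (2019).

\bibitem{Mil26} L. Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $\mathsf{U}^k(\F_p^n)$ norm in the high characteristic}, arXiv:2609.33733.

\bibitem{MS} G. Moshkovitz and A. Shapira, \emph{A tight bound for hypergraph regularity}, Geom. Funct. Anal. 29 (2019).

\bibitem{MW} G. Moshkovitz and D. Woodruff, \emph{A weak regularity lemma for polynomials}, arXiv:2509.21536.

\bibitem{Sze} E. Szemer\'edi, \emph{Regular partitions of graphs}, Colloq. Internat. CNRS 260 (1978).

\bibitem{TW} C. Terry and J. Wolf, \emph{On the quadratic complexity of subsets of $\F_p^n$ of bounded $\mathrm{VC}_2$-dimension}, preprint (2025).

\end{thebibliography}

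\appendix
\section{Proof of Lemma \ref{lem:exact}}\label{app}

The idea is to transfer the problem from $V$ to $\F_p^D$, where there are no exceptional atoms, and to correct the approximating function there by majority vote. The correction is the standard one from low-degree testing \cite{AKKLR}; a version for nilspaces appears in \cite{CS}. We give the details because the constants must be independent of $D$.

Let $\cB=(X_1,\ldots,X_D)$, $w_i=\deg X_i$ and $k=\deg P+1\leq d+1$, where we may assume that $P$ is not constant. Suppose that $P=\Gamma(\cB)$ outside a set of density at most $\eps$.

A \emph{cube} is a map $c:\{0,1\}^k\to\F_p^D$ whose $i$-th coordinate is a multilinear polynomial of degree at most $w_i$, for every $i$. It is \emph{based at} $c(0)$. For $F:\F_p^D\to\F_p$, write
\[
S_F(c)=\sum_{\sigma\in\{0,1\}^k}(-1)^{|\sigma|}F(c(\sigma)).
\]
The map that sends $Y\in\cM_{k+1}$ to $\sigma\mapsto Y(1,\sigma)$ is a linear surjection onto the space of cubes. For a random linear map $A:\F_p^{k+1}\to V$, each point $A(1,\sigma)$ is uniform, and $\sum_\sigma(-1)^{|\sigma|}P(A(1,\sigma))=0$. By equidistribution, a uniformly random cube therefore satisfies
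\begin{equation}\label{eq:test}
\mathbb{P}\big(S_\Gamma(c)\neq0\big)\leq(2^k+1)\eps\leq\eps':=2^{d+2}\eps.
\end{equation}
Define the \emph{vote} of a cube $c$ to be $\Gamma(c(0))-S_\Gamma(c)$, and let $F(z)$ be a most common vote among the cubes based at $z$.

We will use a random array $M:\{0,1\}^k\times\{0,1\}^k\to\F_p^D$ with coordinates
\[
M_i(\sigma,\tau)=\sum_{\substack{J\subseteq[k]\\|J|\leq w_i}}r_{i,J}(\sigma)\prod_{j\in J}\tau_j,
\]
where the $r_{i,J}$ are independent uniformly random multilinear polynomials of degree at most $w_i$. Its law is symmetric in $\sigma$ and $\tau$, and every row $M(\sigma,\cdot)$ and column $M(\cdot,\tau)$ is a cube.

\begin{claim}\label{cl:vote}
For every $z$, a random cube based at $z$ votes for $F(z)$ with probability at least $1-2^{k+1}\eps'$.
\end{claim}

\begin{proof}[Proof of Claim]
Condition on $M(0,0)=z$. Row $0$ and column $0$ are then independent uniform cubes based at $z$. Every other row and column is a uniform cube, because all $w_i\geq1$. By \eqref{eq:test}, with probability at least $1-2^{k+1}\eps'$, $S_\Gamma$ vanishes on all of these other rows and columns. In that event, evaluating $\sum_{\sigma,\tau}(-1)^{|\sigma|+|\tau|}\Gamma(M(\sigma,\tau))$ by rows and by columns shows that row $0$ and column $0$ cast the same vote. The probability that two independent votes agree is at most the probability of the most common vote.
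\end{proof}

\begin{claim}\label{cl:all}
$S_F(c)=0$ for every cube $c$.
\end{claim}

\begin{proof}[Proof of Claim]
Condition on $M(\cdot,0)=c$, which fixes the polynomials $r_{i,\emptyset}$. Row $\sigma$ is then a uniform cube based at $c(\sigma)$, and each column $\tau\neq0$ is a uniform cube. Since $2^k\cdot2^{k+1}\eps'+2^k\eps'\leq2^{3d+6}\eps<1$, Claim \ref{cl:vote} and \eqref{eq:test} give an outcome in which every row $\sigma$ votes for $F(c(\sigma))$ and $S_\Gamma$ vanishes on every column $\tau\neq0$. For this outcome,
\[
S_F(c)=-\sum_\sigma(-1)^{|\sigma|}\sum_{\tau\neq0}(-1)^{|\tau|}\Gamma(M(\sigma,\tau))=-\sum_{\tau\neq0}(-1)^{|\tau|}S_\Gamma(M(\cdot,\tau))=0.\qedhere
\]
\end{proof}

Let $\Delta_i$ be the forward difference operator in the direction of the $i$-th basis vector $\mathbf{e}_i$ of $\F_p^D$. We show that $\Delta_{i_1}\cdots\Delta_{i_l}F=0$ whenever $w_{i_1}+\dots+w_{i_l}\geq k$. By passing to a minimal subsequence with this property, we may assume that $l\leq k$. Then $[k]$ can be partitioned into non-empty sets $J_1,\ldots,J_l$ with $|J_a|\leq w_{i_a}$. For any $z$, the map
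\[
c(\sigma)=z+\sum_{a=1}^l\mathbf{e}_{i_a}\prod_{j\in J_a}\sigma_j
\]
is a cube, and $S_F(c)=(-1)^k\Delta_{i_1}\cdots\Delta_{i_l}F(z)$. This is zero by Claim \ref{cl:all}. Newton's interpolation formula
\[
F(z)=\sum_{0\leq a_1,\ldots,a_D<p}\Delta_1^{a_1}\cdots\Delta_D^{a_D}F(0)\prod_{i=1}^D\binom{z_i}{a_i}
\]
now shows that $F$ is a polynomial of weighted degree at most $k-1=\deg P$.

If $F(z)\neq\Gamma(z)$, then by Claim \ref{cl:vote} at least half of the cubes based at $z$ have $S_\Gamma(c)\neq0$. By \eqref{eq:test}, this happens for at most a $2\eps'$-proportion of $z\in\F_p^D$. Using equidistribution once more, we find that $P$ and $F(\cB)$ differ on a set of density at most
\[
2\eps+2\eps'<\frac1{d+1}\leq1-\frac dp.
\]
Both are polynomials of degree at most $d$, so they are equal by the Schwartz--Zippel lemma. \qed

\end{document}
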